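\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\corank}{corank}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A note on repeated eigenvalues of random symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an $n\times n$ symmetric matrix whose entries above the diagonal are independent and have no atom heavier than $p$. We show that if $p^n\le n^{-C}$, then an eigenvalue of multiplicity $k\ge2$ occurs with probability at most $p^{cnk}$, and the matrix is singular with probability at most $p^{cn}$. This is optimal up to the absolute constants $C$ and $c$. In particular, the threshold for a random graph to have simple spectrum has order $\log n/n$, as Luh and Vu predicted.
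\end{abstract}

\section{Introduction}

A real symmetric matrix has \emph{simple spectrum} if its eigenvalues are distinct. Answering a question of Babai, Tao and Vu \cite{TV} proved that the adjacency matrix of $G(n,1/2)$ has simple spectrum with probability $1-O(n^{-A})$ for every fixed $A$. Their theorem holds for any nonconstant i.i.d.\ entries.

What is the true probability of a repeated eigenvalue, as a function of $n$ and of the heaviest atom of the entries? We study this question in the following model.

\begin{definition}
For $0<p<1$, a real random variable is \emph{$p$-diffuse} if it takes no value with probability greater than $p$. A random real symmetric matrix is \emph{$p$-diffuse} if its entries above the diagonal are independent and $p$-diffuse, and its diagonal is independent of them.
\end{definition}

The entries need not have the same law or any finite moment. If the diagonal is zero and every other entry vanishes with probability $p$, then
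\begin{equation}\label{eq:lower}
\P(\text{the first $k$ rows vanish})\ge p^{nk}.
\end{equation}
If moreover $p^n\ge n^{-1/2}$, then with high probability there are many zero rows.

In the other direction, Nguyen, Tao and Vu \cite{NTV} bounded the probability of a repeated eigenvalue by $\exp(-n^c)$ for subgaussian entries. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS2} reached $e^{-cn}$ for centered i.i.d.\ subgaussian entries, with $c$ depending on the law. For sparse graphs, Luh and Vu \cite{LV} showed that $G(n,q)$ has simple spectrum with high probability when $n^{-1+\delta}\le q\le1/2$, and predicted a threshold of order $\log n/n$. Lopatto and Luh \cite{LL} lowered the range to about $\log^7n/n$. We match \eqref{eq:lower}, up to the constant in the exponent, over the whole range of $p$ and $k$.

\begin{theorem}\label{thm:mult}
There are absolute constants $C,c>0$ such that the following holds. If $M$ is a $p$-diffuse $n\times n$ symmetric matrix, $p^n\le n^{-C}$ and $2\le k\le n$, then
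\[\P(M\text{ has an eigenvalue of multiplicity at least }k)\le p^{cnk}.\]
\end{theorem}

\begin{corollary}\label{cor:graph}
If $C\log n/n\le q\le1/2$, then $G(n,q)$ has simple spectrum with probability at least $1-e^{-cqn}$.
\end{corollary}

\begin{theorem}\label{thm:sing}
There are absolute constants $C,c>0$ such that, if $n\ge2$ and $p^n\le n^{-C}$, every $p$-diffuse $n\times n$ symmetric matrix is singular with probability at most $p^{cn}$.
\end{theorem}

For symmetric sign matrices, an exponential singularity bound was first proved in \cite{CJMS1}, and the sharp rate appears in \cite{OAI}. Liang, Yu and Yu \cite{LYY} recently obtained exponential singularity and rank bounds for general independent entries, so we claim no novelty in Theorem~\ref{thm:sing} for fixed $p$. Its point is the uniformity as $p\to0$. Karingula and Lovett \cite{KL} conjectured a bound of this form for matrices without symmetry.

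Our main idea comes from Do's work on point-hyperplane incidences \cite{Do}, which builds on that of Elekes and T\'oth \cite{ET}. One replaces each rich flat by a flat to which it degenerates, bounds how many flats share a replacement, and counts incidences again. Section~\ref{sec:nondeg} adapts this to high dimensions. The incidence theorems used in \cite{Do} have constants depending on the dimension, so Section~\ref{sec:comp} proves a substitute. The last two sections prove the two theorems, and a closing remark describes what the method misses.

\section{Nondegenerate subspaces}\label{sec:nondeg}

The letters $C,c$ denote positive absolute constants that may change from line to line. We write $v_R$ for the restriction of a vector to the coordinates in $R$, and $M_{RS}$ for a submatrix. Logarithms are natural, and
\[g:=\lceil 1/\log(1/p)\rceil,\qquad\text{so that}\qquad p^g\le e^{-1}.\]

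Suppose $\xi$ has independent coordinates, $h$ of which are $p$-diffuse. An affine subspace $V$ is parametrized by $\dim V$ coordinates. Conditioning on them gives Odlyzko's bound \cite{Od}:
\begin{equation}\label{eq:odl}
\P(\xi\in V)\le p^{h-\dim V}.
\end{equation}

A $p$-diffuse variable with quantile function $Q$ can be written as $Q((j+\zeta)/N)$, where $j\in\{0,\dots,N-1\}$ and $\zeta\in(0,1)$ are uniform and independent. We call conditioning on $\zeta$ \emph{reducing to $N$ values}. The variable then becomes uniform on a list of $N$ numbers, none repeated more than $pN+1$ times. Taking $N$ large and replacing $p$ by $\sqrt p$, we assume from now on that all entries are finitely supported. We also condition on the diagonal.

For $N=2$ the two values coincide with probability at most $\max(0,2p-1)\le p$. So if $x_1,\dots,x_s$ are independent and $p$-diffuse and all $v_i\ne0$, then
\begin{equation}\label{eq:form}
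\sup_{u}\P\Big(\sum_i v_ix_i=u\Big)\le\min\Big(p,\frac{1+p^s}{2}\Big)\le p^{\min(s,g)/4}.
\end{equation}
The last step is trivial if $g=1$. Otherwise it follows from $(1+e^{-z})/2\le e^{-z/4}$ for $0\le z\le2$.

Let $\theta<1/100$ be a small absolute constant, chosen in Section~\ref{sec:mult}. We will work under the assumption
\begin{equation}\label{eq:standing}
n\ge n_0(\theta)\qquad\text{and}\qquad p^{\theta n}\le n^{-10},
\end{equation}
which implies $g\le\theta n$ and $1-\sqrt p\ge1/n$. A finitely supported product probability measure $\mu$ on $\R^n$ is \emph{admissible} if all but at most $\theta n$ of its coordinates are $p$-diffuse. Given such a $\mu$, a linear subspace $V$ is \emph{rich} if $\mu(V)\ge p^{\theta n}$. It is \emph{nondegenerate} if $\mu(V')\le\sqrt p\,\mu(V)$ for every proper subspace $V'\subset V$. Let $\U$ be the family of nondegenerate subspaces of measure at least $p^{3\theta n}$.

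\begin{lemma}\label{lem:core}
Assume \eqref{eq:standing}. Every rich subspace contains a member of $\U$, and every member of $\U$ has codimension at most $4\theta n$. Moreover, there is a set $X$ of at most $p^{-8\theta n}$ points such that each $U\in\U$ is spanned by $X\cap U$.
\end{lemma}

\begin{proof}
Start from a rich subspace. As long as possible, pass to a proper subspace that keeps more than a $\sqrt p$ fraction of the measure. After $j$ steps, \eqref{eq:odl} gives $p^{\theta n+j/2}\le p^{j-\theta n}$, so $j\le4\theta n$. Hence we stop at a member of $\U$. The codimension bound also follows from \eqref{eq:odl}.

Put $\pi=p^{4\theta n}\le n^{-40}$. If $U\in\U$ and $U'\subsetneq U$, then $\mu(U\setminus U')\ge\pi$. So $n$ independent samples from $\mu$ span $U$ with probability at least $\pi^n$, and therefore $|\U|\le\pi^{-n}$. Let $X$ consist of $n$ batches of $\lceil\pi^{-3/2}\rceil$ samples, so that $|X|\le\pi^{-2}$. Until $U$ is spanned, each batch fails to add a new direction of $U$ with probability at most $\exp(-\pi^{-1/2})$. Since $n\pi^{-n}\exp(-\pi^{-1/2})<1$, some choice of $X$ works for all $U$.
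\end{proof}

The set $X$ plays the role of an $\varepsilon$-net. Fix an ordering of $\U$, and say that a rich subspace $V$ \emph{degenerates to} the first $U\in\U$ that it contains. By the lemma, $U$ is determined by $X\cap V$.

We also need a fact about principal submatrices.

\begin{lemma}\label{lem:ext}
Let $A$ be a symmetric $n\times n$ matrix and $R_1\subset[n]$. There is $R\supset R_1$ with $|R|\le2|R_1|$ such that every $v$ supported on $R$ with $(Av)_R=0$ satisfies $Av=0$.
\end{lemma}

\begin{proof}
Let $Z$ be the space of $z$ supported on $R_1$ with $(Az)_{R_1}=0$. Choose $T$ disjoint from $R_1$ such that restriction to $T$ maps $AZ$ bijectively onto $\R^T$. Then $|T|\le|R_1|$. Put $R=R_1\cup T$, and let $v$ be as in the statement. For all $z\in Z$ we have $0=z\cdot Av=(Az)_T\cdot v_T$, so $v_T=0$. Thus $v\in Z$, and $(Av)_T=0$ forces $Av=0$.
\end{proof}

\section{A comparison inequality}\label{sec:comp}

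We compare a random sum with a more concentrated one, following Kahn, Koml\'os and Szemer\'edi \cite{KKS}. For random signs, Hunter, Kwan, Sauermann and Sawhney \cite{HKSS} showed that the gain is exponential in the rank. We need the right dependence on $p$ as well. The proof uses two known results.

\begin{theorem}[Rudelson--Vershynin \cite{RV}]\label{thm:RV}
Suppose $\xi$ has independent coordinates, each lying in any closed interval of length $2\rho$ with probability at most $q$. If $\Pi$ is an orthogonal projection of rank $d$, then $\sup_s\P(|\Pi\xi-s|\le\rho\sqrt d)\le(Cq)^d$.
\end{theorem}

\begin{theorem}[Talagrand \cite{Ta}]\label{thm:Ta}
If $\xi$ has independent coordinates in $[-1,1]$ and $f\ge0$ is convex and $1$-Lipschitz, then $\P(|f(\xi)-(\E f(\xi)^2)^{1/2}|\ge s)\le Ce^{-cs^2}$ for all $s\ge0$.
\end{theorem}

Say that a family of vectors $(u_j)_{j\in J}$ has \emph{weight at least $r$} if $J$ contains disjoint nonempty sets, called \emph{groups}, with two properties. First, each group has size at most $g$, and the sizes add up to at least $r$. Second, picking one vector from each group always gives a linearly independent family. Singleton groups show that the weight is at least the rank.

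\begin{lemma}\label{lem:comp}
There are absolute constants $0<\kappa<1<C_0$ with the following property. To each finitely supported $p$-diffuse variable $x$ one can assign a finitely supported $p^\kappa$-diffuse variable $y$, its \emph{companion}. Let $(x_j)_{j\in J}$ be independent such variables and $(y_j)$ independent companions. If $J=J_1\sqcup\dots\sqcup J_8$ and the real vectors $(u_j)_{j\in J}$ have weight at least $r$, then
\[\sup_s\P\Big(\sum_{j\in J}x_ju_j=s\Big)\le C_0\,p^{\kappa r}\max_{h}\P\Big(\sum_{j\in J_h}y_ju_j=0\Big).\]
\end{lemma}

\begin{proof}
Let $x'$ be an independent copy of $x$ and $z=x+x'$. Fix a small absolute constant $p_1>0$.

\step{1} We split $z$ into a spread part and a narrow part.

We will expose a label $\omega$, which determines numbers $m$ and $w\ge0$, and write $z=m+w(a+b)$. The variable is \emph{active} if $w>0$. Otherwise $\omega$ reveals $z$, and $a=b=0$. Put $\sigma=(\omega,a)$ and $y=z-z^*$, where $z^*$ is a conditionally independent copy of $z$ given $\sigma$.

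Suppose $p\le p_1$. Let $t=\lfloor(5p)^{-1/3}\rfloor$, and reduce each of $x,x'$ to $4t^3$ values, which are distinct. Cut each of the two sets into $4t^2$ runs of $t$ consecutive elements. Sort the runs by diameter, and divide them in this order into $2t$ layers of $2t$ runs. Expose the layers of $x$ and $x'$.

The variable is active if all runs in one of these two layers have diameter at least that of all runs in the other. Say the wider layer is that of $x'$, with ties broken by a fixed rule. Then we also expose the run of $x$, let $w$ and $m$ be its diameter and mean, and put $a=x'/w$ and $b=(x-m)/w$. Given $\omega$, the variable $b$ is centered and lies in an interval of length $1$. An interval of length $w$ meets at most two runs of the wider layer, so $a$ lies in any unit interval with probability at most $1/t$.

Let $[l_i,h_i]$ and $[l'_i,h'_i]$ be the ranges of diameters in the $i$th layers. Two inactive pairs of layers $(i,i')$ and $(j,j')$ with $i<j$ and $i'>j'$ would give $l'_{i'}<h_i\le l_j<h'_{j'}\le l'_{i'}$. So there is at most one inactive pair for each value of $i+i'$. Hence the variable is inactive with probability at most $1/t$, and $y$ is $(2/t)$-diffuse.

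Suppose $p>p_1$. Expose $x'$ and reduce $x$ to two values. Then $z=m+w\epsilon$ for a uniform sign $\epsilon$, and $w=0$ with probability at most $p$. In the active case, use an independent coin to set $(a,b)=(0,\epsilon)$ with probability $1/100$, and $(a,b)=(\epsilon,0)$ otherwise. Now $y$ is $(1-(1-p)/200)$-diffuse.

In both cases $y$ is $p^\kappa$-diffuse for small enough $\kappa$.

\step{2} Perform Step 1 independently for each $j$, and condition on all the labels $\omega_j$. For every orthogonal projection $\Pi$ of rank $d$ on a set of active coordinates,
\begin{equation}\label{eq:ab}
\P(|\Pi b|>\rho\sqrt d)\le C\eta^d\qquad\text{and}\qquad\sup_s\P(|\Pi a-s|\le\rho\sqrt d)\le C\eta^d.
\end{equation}
Here $(\rho,\eta)=(\sqrt t,t^{-1/3})$ if $p\le p_1$, and $(\rho,\eta)=(1/2,e^{-c})$ otherwise.

Indeed, let $p\le p_1$. Hoeffding's inequality and a $1/2$-net of the sphere bound the first probability by $5^de^{-td/2}$. Theorem~\ref{thm:RV} bounds the second by $(C/\sqrt t)^d$. For $p>p_1$, both bounds follow from Theorem~\ref{thm:Ta}, since $\E|\Pi b|^2=0.01d$ and $\E|\Pi a-s|^2\ge0.99d$.

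\step{3} Fix $h$. Let $r_h$ be the number of elements of $J_h$ that lie in groups, and put $Z=\sum_{j\in J_h}z_ju_j$ and $\sigma=(\sigma_j)_{j\in J_h}$. There are sets $W_\sigma$ with
\begin{equation}\label{eq:W}
\P(Z\notin W_\sigma)\le Cp^{cr_h}\qquad\text{and}\qquad\sup_s\P(s\in W_\sigma)\le Cp^{cr_h}.
\end{equation}

To see this, define $\Phi(\xi)=\sum_j w_j\xi_ju_j$ on the active coordinates of $J_h$. Let $d$ be its rank and $\Pi$ the projection onto $(\ker\Phi)^\perp$. Then $d$ is at least the number of groups with an active element in $J_h$.

If $p\le p_1$, the groups are singletons, and $d<d_0:=r_h/2$ has probability at most $2^{r_h}t^{-r_h/2}$. If $p>p_1$, a group with $s\le g$ elements in $J_h$ has an active one with probability at least $1-p^s\ge cs\log(1/p)$. Here we apply Chernoff's inequality with $d_0:=\frac c2r_h\log(1/p)$. In both cases $\P(d<d_0)$ and $\eta^{d_0}$ are at most $p^{cr_h}$, after decreasing $c$.

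Let $W_\sigma$ be empty if $d<d_0$, and otherwise let
\[W_\sigma=\sum_{j\in J_h}(m_j+w_ja_j)u_j+\Phi\big(\{\xi:|\xi|\le\rho\sqrt d\}\big).\]
When $d\ge d_0$, the event $Z\notin W_\sigma$ implies $|\Pi b|>\rho\sqrt d$. The event $s\in W_\sigma$ puts $\Pi a$ in a ball of radius $\rho\sqrt d$ that is determined by $s$ and the labels. So \eqref{eq:ab} gives \eqref{eq:W}.

\step{4} We deduce the inequality.

Let $\nu_\sigma$ be the conditional law of $Z$, so that $\Gamma_h:=\P(\sum_{J_h}y_ju_j=0)=\E\|\nu_\sigma\|_2^2$. Take independent copies $Z_1,\dots,Z_4$ of $Z$, and let $f(s)=\P(Z_3+Z_4-Z_2=s)$. By Cauchy--Schwarz and convexity, $f\le\|\E\nu_\sigma\|_2^2\le\Gamma_h$. Thus also $\sum_sf(s)^2\le\Gamma_h$. Splitting according to whether $Z\in W_\sigma$ and applying Cauchy--Schwarz again,
\[\P(Z_1+Z_2=Z_3+Z_4)=\E f(Z)\le\Gamma_h\P(Z\notin W_\sigma)+\Big(\Gamma_h\sum_s\P(s\in W_\sigma)f(s)^2\Big)^{1/2}\le Cp^{cr_h}\Gamma_h.\]
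The possible values of the vectors $x_ju_j$ generate a free abelian group of finite rank. Let $\phi_h$ be the characteristic function of $\sum_{J_h}x_ju_j$ on the dual torus. The probability just bounded equals $\int|\phi_h|^8$. By Fourier inversion and H\"older's inequality, every atom of $\sum_Jx_ju_j$ has mass at most $\prod_h(\int|\phi_h|^8)^{1/8}$. Since $\sum_hr_h\ge r$, the lemma follows.
\end{proof}

We next bound the corank of a block without symmetry, by the swapping argument of \cite{KKS,HKSS}. For fixed $p$, see also \cite{Po}.

\begin{lemma}\label{lem:iid}
There is an absolute $\delta_0>0$ such that the following holds for $m\ge16$ and $0<\delta\le\delta_0$. If an $m\times m$ matrix $B$ has independent, finitely supported $p$-diffuse entries, then
\[\E\,p^{-\delta m\corank B}\le(m+1)\,p^{-C\delta mg}.\]
\end{lemma}

\begin{proof}
It suffices to prove $\P(\corank B=\ell)\le C^mp^{cm\ell}$. Since $p^g\le e^{-1}$, each $\ell$ above a large multiple of $g$ then contributes at most $1$ to the expectation.

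Let $h=\lfloor m/16\rfloor$, and split the columns into eight parts of size at least $2h$. For a row and a part, form the vector $Y$ that has independent companions of the row's entries on that part and zeros elsewhere. This gives $8m$ random vectors. For a subspace $V$ of codimension $\ell$, let $\rho(V)$ be the maximum, over the rows, of the probability that the row lies in $V$.

If the row space is $V$, then some $\ell$ rows lie in the span of the others. So the spaces with $\rho(V)\le2C_0p^{\kappa h}$ have total probability at most $2^m(2C_0p^{\kappa h})^\ell$.

For any other $V$, apply Lemma~\ref{lem:comp} in $\R^m/V$. One of the vectors $Y$ satisfies $\P(Y\in V)\ge\rho(V)p^{-\kappa\ell}/C_0\ge2p^{\kappa h}$. By \eqref{eq:odl}, $Y$ lies in a given space of dimension less than $h$ with probability at most $p^{\kappa h}$. Hence $h$ independent copies $Y_1,\dots,Y_h$ are linearly independent elements of $V$ with probability at least $(\rho(V)p^{-\kappa\ell}/(2C_0))^h$.

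Take these copies independent of $B$. If this event occurs and the row space is $V$, then some set $T$ of $h$ rows can be replaced by the $Y_i$ without changing the span. The rows in $T$ lie in $V$ with probability at most $\rho(V)^h$. Cancelling this factor gives
\[\P(\text{the row space is }V)\le(2C_0p^{\kappa\ell})^h\sum_{|T|=h}\P(Y_1,\dots,Y_h\text{ and the rows outside $T$ span }V).\]
The sum over $V$ is at most $8m\,2^m(2C_0p^{\kappa\ell})^h$, as required.
\end{proof}

\section{Proof for repeated eigenvalues}\label{sec:mult}

Here is the plan. If $M$ has a repeated eigenvalue, then some of its rows are orthogonal to an eigenspace $K$ of the minor left by deleting them. This is unlikely unless $K^\perp$ is rich. A rich $K^\perp$ degenerates to some $U\in\U$, and once a few rows are exposed, at most $n$ possible eigenspaces share the same $U$. Lemma~\ref{lem:comp} turns the union bound over these spaces into a count of incidences $K_S\subset\ker Y$, where $S$ indexes the unexposed rows and $Y$ is built from independent off-diagonal blocks. (Passing to a block matrix by a Fourier comparison is an idea from \cite{CJMS1}.) A matrix $Y$ has many incidences only if its corank is large, which Lemma~\ref{lem:iid} makes unlikely.

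\begin{proposition}\label{prop:rich}
Let $\theta$ be a small enough absolute constant and assume \eqref{eq:standing}. Let $\mu$ be admissible, let $M$ be a $p$-diffuse $n\times n$ symmetric matrix, and let $k\ge1$. The probability that $M$ has a $k$-dimensional eigenspace $K$ with $K^\perp$ rich is at most $p^{cnk}$.
\end{proposition}

\begin{proof}
Take $\theta$ so small that $[n]$ has at most $e^{\kappa n/48}$ subsets of size at most $34\theta n$.

\step{1} We may assume that no eigenspace of $M$ has a subspace of dimension at least $k/2$ supported on at most $17\theta n$ coordinates.

Indeed, suppose there is such a subspace, with eigenvalue $\lambda$ and support $R_1$. Apply Lemma~\ref{lem:ext} to $M-\lambda$ to get $R$. The $\lambda$-eigenspace of $M_{RR}$ has dimension at least $k/2$ and contains a vector with at least $|R|/2$ nonzero coordinates. It is orthogonal to each of the at least $n/2$ rows outside $R$.

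Given $R$ and $M_{RR}$, there are at most $n$ choices for this eigenspace. By \eqref{eq:odl} and \eqref{eq:form}, the rows outside $R$ are orthogonal to it independently, each with probability at most
\[\min\big(p^{k/2},\,p^{\min(|R|,g)/8}\big)\le p^{k/4+\min(|R|,g)/16}.\]
So the excluded event has probability at most
\[np^{nk/8}\sum_{1\le|R|\le34\theta n}p^{n\min(|R|,g)/32}\le2np^{nk/8}.\]
Here the sets with $|R|\le g$ contribute at most $\sum_{s\ge1}(np^{n/32})^s\le1$ to the sum, and the others at most $e^{\kappa n/48-n/32}\le1$.

\step{2} After a few rows are exposed, each $U\in\U$ accounts for at most $n$ eigenspaces.

Let $K=\ker(M-\lambda)$ be as in the proposition, and let $K^\perp$ degenerate to $U$. Then $K\subset U^\perp$ and $\dim U^\perp\le4\theta n$. We claim there is a set $R$ with $|R|\le16\theta n$ such that, writing $S=[n]\setminus R$:
\begin{itemize}
\item[(i)] $K=\{v\in U^\perp:((M-\lambda)v)_R=0\}$;
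\item[(ii)] for some $\lambda'$, the map $v\mapsto((M-\lambda')v)_R$ is injective on $U^\perp$;
\item[(iii)] $\dim\ker(M_{RR}-\lambda)<k/2$;
\item[(iv)] the restriction $K_S$ has dimension at least $k/2$ and support of size at least $g$.
\end{itemize}
Indeed, $4\theta n$ rows suffice for (i). Another $4\theta n$ suffice for (ii), with $\lambda'$ any number that is not an eigenvalue. Both properties survive when we enlarge the set by Lemma~\ref{lem:ext}, applied to $M-\lambda$. Now (iii) and (iv) follow from Step 1, because $g\le\theta n$.

Fix $R$ and condition on the rows in $R$. Call $(\lambda,K)$ a \emph{candidate} if $\dim K=k$, the space $K^\perp$ is rich, and (i)--(iv) hold for the $U$ to which it degenerates. The set of candidates depends only on the exposed rows. For a given $U$, properties (i) and (ii) make $\lambda$ a root of a fixed nonzero polynomial of degree at most $n$. By (i), $\lambda$ determines $K$. So each $U$ has at most $n$ candidates.

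\step{3} We pass from $M$ to block matrices.

Split $S$ into sets $I_b,I'_b$, indexed by $b\in\mathbb Z/8$, of size $m$ or $m+1$, where $m=\lfloor|S|/16\rfloor\ge n/20$. Put $I=\bigcup_bI_b$ and $I'=\bigcup_bI'_b$. The eight sets $J_h=\bigcup_bI_b\times I'_{b+h}$ partition $I\times I'$. Let $Y_h$ be the symmetric $S\times S$ matrix that has independent companions of $M_{ij}$ in the positions $(i,j)\in J_h$, their mirror images, and zeros elsewhere. We claim that every candidate satisfies
\begin{equation}\label{eq:gain}
\P\big(K\subset\ker(M-\lambda)\big)\le C_0\,p^{\kappa n(k+g)/24}\sum_h\P(K_S\subset\ker Y_h).
\end{equation}

Indeed, let $V$ be the $S\times k$ matrix whose columns are the restrictions of a basis of $K$, and let $V_j$ be its rows. The event on the left prescribes $M_{SS}V$. After conditioning on the entries inside $I$ and inside $I'$, it prescribes $\sum_{(i,j)\in I\times I'}M_{ij}u_{ij}$. Here the matrix $u_{ij}$ has $V_j$ in row $i$, has $V_i$ in row $j$, and is zero elsewhere. We bound the weight of $(u_{ij})$ in two ways, using (iv).

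One of the two sides, say $I'$, has at least $k/4$ linearly independent rows $V_j$. The $u_{ij}$ with $i\in I$ and these $j$ are linearly independent, as one sees from their rows in $I$. Also, one of the two sides, say $I'$ again, contains a set $T$ of $\lceil g/2\rceil$ indices with $V_j\ne0$. Then the sets $\{i\}\times T$ with $i\in I$ can serve as groups. Since $|I|,|I'|\ge n/3$, the weight is at least $\frac n3\max(k/4,g/2)\ge n(k+g)/24$. Lemma~\ref{lem:comp} now gives \eqref{eq:gain}.

\step{4} If an $S\times S$ matrix $Y$ has corank $\ell$, then at most $p^{-9\theta n(\ell+k+1)}$ candidates satisfy $K_S\subset\ker Y$.

Indeed, such a $K$ lies in
\[E_\lambda=\{v\in\R^n:((M-\lambda)v)_R=0,\ Yv_S=0\},\]
which has dimension at most $\ell+k$ by (iii). Let $X$ be the set from Lemma~\ref{lem:core}. View the points of $X\cap K^\perp$ as linear functionals on $E_\lambda$, and choose a spanning subset $X_0$ of size at most $\ell+k$. Then $F=E_\lambda\cap X_0^\perp$ contains $K$, and
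\[X\cap K^\perp=X\cap F^\perp.\]

There are at most $(|X|+1)^{\ell+k}$ choices of $X_0$. For each of them, $F$ is the kernel of a matrix $A(\lambda)$ that has $n$ columns and entries affine in $\lambda$. A point $x$ lies in $F^\perp$ exactly when appending the row $x$ does not raise the rank. Each of the $|X|+1$ ranks involved is constant outside a set of at most $n$ values of $\lambda$. So $X\cap F^\perp$ takes at most $n(|X|+1)+1$ values.

The set $X\cap K^\perp$ determines $U$, and $U$ has at most $n$ candidates. The total is at most $2n^2(|X|+1)^{\ell+k+1}$, which is within the claimed bound by \eqref{eq:standing}.

\step{5} We sum over the candidates.

The matrix $Y_h$ is a direct sum of eight matrices of the form $\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$. Taking an $m\times m$ submatrix $B_b$ of each block, we get
\[\corank Y_h\le16+2\sum_b\corank B_b.\]
The $B_b$ are independent and have independent $p^\kappa$-diffuse entries. For small $\theta$, Lemma~\ref{lem:iid} applies with $p^\kappa$ in place of $p$ and $\delta=360\theta/\kappa$. Together with \eqref{eq:standing} it gives
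\[\E\,p^{-9\theta n\corank Y_h}\le p^{-C\theta ng},\]
where $C$ does not depend on $\theta$. By \eqref{eq:gain} and Step 4, the probability that some candidate satisfies $K\subset\ker(M-\lambda)$ is at most
\[8C_0\,p^{\kappa n(k+g)/24}\,p^{-9\theta n(k+1)-C\theta ng}\le p^{\kappa n(k+g)/48},\]
once $\theta$ is small enough. There are at most $e^{\kappa n/48}\le p^{-\kappa ng/48}$ choices of $R$. Adding the bound from Step 1, we obtain $p^{\kappa nk/48}+2np^{nk/8}\le p^{cnk}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Suppose first that $n\le2n_0$. The discriminant of the characteristic polynomial of $M$ has degree at most $n^2$ in the off-diagonal entries. It is not identically zero, because a symmetric tridiagonal matrix with nonzero entries next to the diagonal has simple spectrum. By the Schwartz--Zippel argument it vanishes with probability at most $n^2p$. For large $C$ this is at most $\sqrt p$, which suffices.

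Now let $n>2n_0$. For large $C$, assumption \eqref{eq:standing} holds in every dimension between $n/2$ and $n$. Suppose $\ker(M-\lambda)$ has dimension exactly $k$, and put $j=\lfloor k/2\rfloor\ge k/3$. Choose a set $T$ of $j$ coordinates such that the kernel projects onto $\R^T$. Let $M'$ be the minor obtained by deleting the rows and columns in $T$.

If $v$ is supported outside $T$ and $(M'-\lambda)v=0$, then $(M-\lambda)v$ is supported on $T$. It is also orthogonal to $\ker(M-\lambda)$, so it vanishes. Hence $K=\ker(M'-\lambda)$ has dimension $k-j$ and is orthogonal to the $j$ deleted rows.

Fix $T$. The deleted rows, restricted to the complement of $T$, are independent of each other and of $M'$, and their laws are admissible. Apply Proposition~\ref{prop:rich} to $M'$ and each of these laws. Outside an event of probability $jp^{c(n-j)(k-j)}$, no eigenspace of dimension $k-j$ has a rich orthogonal complement for any of them. Each of these at most $n$ eigenspaces is then orthogonal to all $j$ rows with probability at most $p^{\theta(n-j)j}$. So multiplicity exactly $k$ occurs with probability at most
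\[n^j\big(jp^{cnk/4}+np^{\theta nk/6}\big).\]
For large $C$ this is at most $p^{c'nk}$ with $c'$ absolute. Summing over all larger multiplicities proves the theorem.
\end{proof}

Corollary~\ref{cor:graph} is the case $p=1-q$ and $k=2$.

\section{Proof for singularity}

The same five steps apply to the solution of an inhomogeneous system.

\begin{proposition}\label{prop:affine}
Let $\theta,\mu,M$ be as in Proposition~\ref{prop:rich}, and fix $w\ne0$. The probability that $M$ is invertible and $(M^{-1}w)^\perp$ is rich is at most $p^{cn}$.
\end{proposition}

\begin{proof}
Put $v=M^{-1}w$, $K=\R v$, $k=1$ and $\lambda=0$. Since $M$ is invertible, Lemma~\ref{lem:ext} now produces sets $R$ with $M_{RR}$ invertible. We go through the steps of the previous proof.

\step{1} If the support $R_1$ of $v$ has size at most $17\theta n$, then $v_R=M_{RR}^{-1}w_R$ is determined by $M_{RR}$. Each row outside $R$ satisfies a prescribed equation with at least $|R|/2$ nonzero coefficients. So the same bound $2np^{n/8}$ holds.

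\step{2} Let $v^\perp$ degenerate to $U$. Choose $R$ with $|R|\le16\theta n$ such that $M_{RR}$ is invertible and $u\mapsto(Mu)_R$ is injective on $U^\perp$. After the rows in $R$ are exposed, a candidate is a vector $v$ such that $v^\perp$ is rich, its $U$ has this injectivity property, $(Mv)_R=w_R$, and $v_S$ has at least $g$ nonzero coordinates. Each $U$ has at most one candidate.

\step{3} The event $Mv=w$ prescribes $M_{SS}v_S$. So its probability is bounded by the right side of \eqref{eq:gain}.

\step{4} Replace $E_\lambda$ by the single space $\{u:(Mu)_R\in\R w_R,\ Yu_S=0\}$, which has dimension at most $\ell+1$. The same count applies.

\step{5} The summation is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Bounded $n$ is handled as before. The determinant is a nonzero polynomial in the off-diagonal entries, as one sees by making them all equal and large. So let $n$ be large. By Theorem~\ref{thm:mult}, it is enough to consider corank exactly $1$.

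Deleting a coordinate in the support of the kernel leaves an invertible minor $M'$, by the argument in the proof of Theorem~\ref{thm:mult}. At the cost of a factor $n$, fix this coordinate. If $x$ is the deleted row and $d$ its diagonal entry, then $x^TM'^{-1}x=d$. Let $P$ be the probability that $M'$ is invertible and this equation holds.

We use the decoupling of Costello, Tao and Vu \cite{CTV}. Write $x=x_1+x_2$, where $x_2$ is the part of $x$ on $\lfloor\theta(n-1)\rfloor$ fixed coordinates, and take independent copies $x_1',x_2'$. By two applications of Cauchy--Schwarz given $M'$, and then Jensen's inequality, the equation holds for all four of $x_1+x_2$, $x_1'+x_2$, $x_1+x_2'$, $x_1'+x_2'$ with probability at least $P^4$. The alternating sum of these four equations gives
\[P^4\le\P\big(M'\text{ is invertible and }(x_1-x_1')^TM'^{-1}(x_2-x_2')=0\big).\]
The law of $x_1-x_1'$ is admissible, and $w=x_2-x_2'$ vanishes with probability at most $p^{\lfloor\theta(n-1)\rfloor}$. Conditioning on $w$ and applying Proposition~\ref{prop:affine}, we get
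\[P^4\le p^{\lfloor\theta(n-1)\rfloor}+p^{c(n-1)}+p^{\theta(n-1)}.\]
Since $p^n\le n^{-C}$, this gives $nP\le p^{c'n}$ for an absolute $c'>0$.
\end{proof}

\begin{remark}
We locate the threshold in Corollary~\ref{cor:graph} only up to a constant factor. For $q=(1+\varepsilon)\log n/n$ the matrices $Y_h$ have many zero rows, and the expectation in Step 5 is too large. The method also does not give the best value of $c$.
\end{remark}

\end{document}
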